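\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
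\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dpr}{^{\prime\prime}}
\newcommand{\ov}{\overline}
\newcommand{\is}{\mathrm{is}}

\begin{document}

\title{Classification of non mixing free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to isomorphism all free Araki--Woods factors $\Gamma(\mu,m)\dpr$ whose almost periodic part has dimension at least two or whose weakly mixing part is not mixing. The main invariant is a saturation $\ov\mu$ of the spectral measure. Its measure class is a complete invariant whenever $\mu$ has a nonzero atom. For the Cantor measure, the factor determines the representation. We also classify all free Araki--Woods factors up to state preserving isomorphism, and we prove that $\Gamma(\lambda+\delta_0,1)\dpr\cong\Gamma(\lambda,1)\dpr$ for the Lebesgue measure $\lambda$. This answers two questions of Houdayer, Shlyakhtenko and Vaes.
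\end{abstract}

\maketitle

\section{Introduction}

Shlyakhtenko's free Araki--Woods factors \cite{Sh96} are the type III counterparts of the free group factors. An orthogonal representation of $\R$ of dimension at least two is described by a finite symmetric measure $\mu=\mu_a+\mu_c$, with atomic part $\mu_a$ and continuous part $\mu_c$, and a symmetric multiplicity function $m$. It gives rise to a factor $\Gamma(\mu,m)\dpr$ with a free quasi-free state. For atomic $\mu$ not concentrated on $\{0\}$, these factors are classified in \cite{Sh96} by the group $\Lambda$ generated by the atoms. In general, they cannot be classified by countable structures \cite{STV17}. Various families have been distinguished by Connes' $\tau$-invariant and by free entropy methods \cite{Sh97b,Sh02,Ha15,HJKN24}.

The first classification theorem beyond the atomic case is due to Houdayer, Shlyakhtenko and Vaes \cite{HSV16}. When $\mu$ has a nonzero atom, they prove that isomorphic factors are isomorphic in a state preserving way, so that the class of $\bigvee_{k\ge1}\mu^{\ast k}$ is an invariant. This yields a classification under the further assumption $\mu_c\ast\mu_c\prec\mu_c$. They also show that their invariant is incomplete in general, and they leave open whether the class of $\mu_c\ast\delta_\Lambda$ is an invariant. Isono \cite{Is26} recently extended their invariant to the $q$-deformed factors. These results all require a state with a nonamenable centralizer.

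In this paper, we determine the complete invariant, and we do so in a range that includes all weakly mixing representations that are not mixing. Normalize $\mu$ to be a probability measure and put $\om_\mu=\sum_{k\ge0}2^{-k-1}\mu^{\ast k}$, where $\mu^{\ast0}=\delta_0$. We need three notions.
\begin{itemize}
\item The \emph{saturation} of $\mu$ is the measure
$$\ov\mu=\int_\R \om_\mu\wedge(\mu\ast\delta_y)\;d\om_\mu(y)\;.$$
\item The \emph{isolated part} $\mu_\is$ is the largest restriction of $\mu_c$ such that $\mu_\is\ast\delta_y\perp\om_\mu$ for $\mu$-almost every $y\ne0$.
\item We call $\mu$ \emph{mobile} if for every $\eps>0$, there is a set of positive $\mu_c$-measure of $y\in\R$ for which the $\om_\mu$-singular part of $\mu_c\ast\delta_y$ has mass less than $\eps$.
\end{itemize}
We put $m(0)=0$ if $\mu(\{0\})=0$. We denote by $d(\mu,m)$ the dimension of the almost periodic part, that is, the sum of $m(x)$ over the atoms $x$ of $\mu$.

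\begin{letterthm}\label{thmA}
Assume that $d(\mu,m)\ge2$, or that the Fourier transform of $\mu_c$ does not tend to zero at infinity. Let $(\nu,n)$ be arbitrary. Then $\Gamma(\mu,m)\dpr\cong\Gamma(\nu,n)\dpr$ if and only if $\ov\mu\sim\ov\nu$ on $\R\setminus\{0\}$ and one of the following holds.
\begin{itemize}
\item[(i)] $\mu$ has a nonzero atom.
\item[(ii)] $m(0),n(0)\ge2$, and $n=cm$ holds $\mu_\is$-almost everywhere for some constant $c>0$.
\item[(iii)] $m(0)=n(0)\le1$, and $n=m$ holds $\mu_\is$-almost everywhere.
\item[(iv)] $m(0),n(0)\le1$, and $\mu$ is mobile.
\end{itemize}
These conditions are sufficient without any assumption on $(\mu,m)$.
\end{letterthm}

In particular, the hypothesis $\mu_c\ast\mu_c\prec\mu_c$ disappears from the classification in \cite{HSV16}, and the question recalled above has a negative answer.

\begin{lettercor}\label{corB}
The factors $\Gamma(\mu,m)\dpr$ for which $\mu$ has a nonzero atom are exactly classified by the measure class of $\ov\mu$. The class of $\mu_c\ast\delta_\Lambda$ is not an invariant of these factors.
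\end{lettercor}

For many continuous measures, the factor remembers the entire representation.

\begin{lettercor}\label{corC}
Assume that for some sequence $(t_k)$, the functions $x\mapsto e^{it_kx}$ converge weak$^*$ in $\rL^\infty(\mu)$ to a function $\chi$ with $0<|\chi|<1$ almost everywhere. Then $\Gamma(\mu,m)\dpr\cong\Gamma(\nu,n)\dpr$ if and only if $\mu\sim\nu$ and $m=n$ almost everywhere. This applies to the symmetric middle thirds Cantor measure.
\end{lettercor}

The opposite happens for absolutely continuous measures. The last isomorphism below answers the question raised at the end of \cite[Section 7]{HSV16}.

\begin{lettercor}\label{corD}
If $0\neq\mu_c\prec\lambda$ and $d(\mu,m)\le1$, then $\Gamma(\mu,m)\dpr\cong\Gamma(\lambda,1)\dpr$. In particular, $\Gamma(\lambda+\delta_0,1)\dpr\cong\Gamma(\lambda,1)\dpr$.
\end{lettercor}

No isomorphism between the last two factors preserves the free quasi-free states. For state preserving isomorphisms, we obtain a classification with no hypothesis at all.

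\begin{letterthm}\label{thmE}
There is an isomorphism $\Gamma(\mu,m)\dpr\cong\Gamma(\nu,n)\dpr$ preserving the free quasi-free states if and only if $\ov\mu\sim\ov\nu$ on $\R\setminus\{0\}$ and either $\mu$ has a nonzero atom, or $\min(m(0),2)=\min(n(0),2)$ and $m=n$ holds $\mu_\is$-almost everywhere.
\end{letterthm}

We do not prove that the conditions in Theorem \ref{thmA} are necessary when $d(\mu,m)\le1$ and the Fourier transform of $\mu_c$ vanishes at infinity; see Section \ref{sec.further}. The recent theorem that all free group factors are isomorphic \cite{OAI26,Sh26} is needed only when $\mu$ has no nonzero atom and $m(0)\ge2$. Corollaries \ref{corB}, \ref{corC} and \ref{corD} do not depend on it.

Our main tool is Proposition \ref{prop.dominant}. When a generator of one free Araki--Woods presentation is expanded in words of another, every word has a letter whose spectral measure is quasi-invariant under all the other letters. In Section \ref{sec.criterion}, weak limits of the modular group replace the nonamenable centralizer of \cite{HSV16} and make this tool available for two different states.

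Several ingredients come from earlier work. Canonical subalgebras generated by spectral subspaces appear in \cite[Theorem 7.1]{HSV16}, and Lemma \ref{lem.conj} is in the spirit of \cite[Theorem 3.1]{HSV16}. Lemma \ref{lem.absorb}(iv) is close to the dichotomy behind Host's theorem \cite{Ho91}. Lemma \ref{lem.AO} adapts the Akemann--Ostrand argument as used by Ozawa \cite{Oz03}. Obtaining isomorphisms from equivalences of bimodules goes back to \cite{Sh97b}; see also \cite{Ra12,KW24}. The limit procedure that ends the proof of Theorem \ref{thm.absorb} is a variant, with a moving state, of the one in \cite{OAI26,Sh26}. The automorphisms to which we apply it are different.

\tableofcontents

\section{Preliminaries}

Hilbert spaces are separable, and a \emph{representation} is a continuous unitary representation of $\R$. Its \emph{spectral type} is the measure class of its generator, and $L[F]$ is the spectral subspace of $L$ for a Borel set $F\subset\R$. On a tensor product, the joint spectral type of the generators of the legs is the product of their types. We refer to these generators as \emph{spectral variables}. The reflection of a measure $\rho$ is $\check\rho$. A standard reference for modular theory is \cite{Ta03}.

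\subsection*{Free Araki--Woods factors}
Let $H$ be a complexified orthogonal representation, with group $U_t=e^{itX}$ and conjugation $J$. Write $H=H_a\oplus H_c$ for its almost periodic and weakly mixing parts, and put $S=Je^{X/2}$. The von Neumann algebra $\Gamma(H)$ acts on the full Fock space $\cF(H)$. It is generated by the operators $s(\xi)=\ell(\xi)+\ell(S\xi)^*$, where $\xi$ has bounded spectrum. It always carries the vacuum state, with vector $\Om$, whose modular group acts on $H^{\ot k}$ as $U_t^{\ot k}$. The commutant is generated by the operators $s'(\xi)=r(\xi)+r(Je^{-X/2}\xi)^*$, where $r$ denotes right creation. The Wick word with $W(\zeta)\Om=\zeta$ is
\begin{equation}\label{eq.wick}
W(\xi_1\ot\cdots\ot\xi_k)=\sum_{j=0}^k\ell(\xi_1)\cdots\ell(\xi_j)\,\ell(S\xi_{j+1})^*\cdots\ell(S\xi_k)^*\;.
\end{equation}
By \cite{Sh96}, $\Gamma(H\oplus K)=\Gamma(H)\ast\Gamma(K)$, and $\Gamma(H)$ is a type III factor if $H_c\ne0$. If $\mu$ has no nonzero atom, the centralizer is $\Gamma(H_a)=\rL(\F_{m(0)})$. Here $\rL(\F_0)=\C$, and $\rL(\F_1)$ is diffuse abelian. We use the following results.
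\begin{itemize}
\item[(F1)] If $\mu$ has a nonzero atom, there is a state preserving isomorphism $\Gamma(\mu,m)\dpr\cong\Gamma(\mu\ast\delta_\Lambda,\infty)\dpr$, where $\delta_\Lambda$ is a finite atomic measure with set of atoms $\Lambda$ \cite[Theorem 4.1]{HSV16}.
\item[(F2)] Let $\Gamma(\mu,m)\dpr\cong\Gamma(\nu,n)\dpr$ and $d(\mu,m)\ge2$. Then $d(\nu,n)\ge2$ and $\om_\mu\sim\om_\nu$, and there is a state preserving isomorphism between corners given by nonzero projections in the centralizers. If $\mu$ has a nonzero atom, there is a state preserving isomorphism of the whole factors \cite[Corollary C and Theorem 5.3]{HSV16}.
\item[(F3)] An amenable von Neumann subalgebra of $\Gamma(H)$ that is invariant under the modular group is contained in $\Gamma(H_a)$ \cite{BH16}.
\item[(F4)] For $2\le k\le\infty$, all nonzero corners of $\rL(\F_k)$ are isomorphic to $\rL(\F_\infty)$ \cite{OAI26}; see also \cite{Sh26}.
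\end{itemize}

\subsection*{Bimodules}
Let $B$ be a von Neumann algebra with a faithful normal state. For a representation $L$, we equip the $B$-bimodule $\cE(L)=\rL^2(B)\ot L\ot\rL^2(B)$ with the tensor product flow, using the modular group on the outer legs. If $L=H$ is orthogonal, $\cE(H)$ has the conjugation $\cJ(a\ot\xi\ot b)=Jb\ot J\xi\ot Ja$. Note that $L\oplus\ov L$ is always orthogonal, and that $H_c=L\oplus\ov L$ for $L=H[(0,\infty)]\cap H_c$.

\begin{lem}\label{lem.bimod}
{\rm(i)} A bimodular unitary $V:\cE(L)\to\cE(L')$ intertwining the flows induces a state preserving isomorphism $B\ast\Gamma(L\oplus\ov L)\to B\ast\Gamma(L'\oplus\ov{L'})$. It is the identity on $B$ and acts as $V\oplus\cJ V\cJ$ on $\cE(L\oplus\ov L)$.

{\rm(ii)} Let $(B,\tau)$ be a ${\rm II_1}$ factor and $p\in B$ a nonzero projection. Let $H$ and $K$ have the same continuous spectral type, with multiplicities $m$ and $\tau(p)^{-2}m$. There is a state preserving isomorphism $p(B\ast\Gamma(H))p\cong pBp\ast\Gamma(K)$ that is the identity on $pBp$ and maps $p\cE(H[F])p$ onto $\cE(K[F])$ for every Borel set $F$.
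\end{lem}

\begin{proof}
The standard Hilbert space of $N=B\ast\Gamma(H)$ is the Fock space of $\cE=\cE(H)$ over $B$. Put $\cS=\cJ D^{1/2}$, where $D^{it}$ is the flow on $\cE$. Let $\Gamma_B(\cE)$ be generated by $B$ and the operators $s(\zeta)=\ell(\zeta)+\ell(\cS\zeta)^*$, where $\zeta\in\operatorname{dom}\cS$ and both $\zeta$ and $\cS\zeta$ are right bounded. This algebra depends only on the bimodule, its flow and its conjugation. We claim that it equals $N$.

We have $s(a\Om\ot\xi\ot b\Om)=as(\xi)b$. The span of these vectors is dense and flow invariant, hence a core for $\cS$. Given $\zeta$ as above, take $\zeta_k\to\zeta$ in this span, in the graph norm. For $x'\in N'$, we have $\|\ell(\zeta_k-\zeta)x'\Om\|\le\|x'\|\,\|\zeta_k-\zeta\|$, and similarly for $\cS\zeta$. So the matrix coefficients of $s(\zeta_k)\in N$ between vectors in $N'\Om$ converge to those of $s(\zeta)$. Therefore $s(\zeta)$ commutes with $N'$. This proves the claim and (i).

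For (ii), take partial isometries $v_i\in B$ with $v_1=p$, $v_i^*v_i\le p$ and $\sum_iv_iv_i^*=1$. Then $pNp$ is generated by $pBp$ and the elements $v_i^*s(\zeta)v_j=s(v_i^*\zeta v_j)$, so that $pNp=\Gamma_{pBp}(p\cE p)$. The bimodule $p\rL^2(B)\ot\rL^2(B)p$ has dimension $\tau(p)^{-2}$ over $pBp\ovt(pBp)^{\rm op}$. Hence $p\cE(H[(0,\infty)])p\cong\cE(K[(0,\infty)])$ as bimodules with a flow, and we conclude as in (i).
\end{proof}

\subsection*{A dilation for the relative modular group}
Let $(M,\vphi)=\Gamma(H)$ and let $\psi$ be any faithful normal state on $M$. We work in the standard form, with canonical vectors $\xi_\vphi$ and $\xi_\psi$. Put $w_t=[D\vphi:D\psi]_t$ and $e^{itA}=\Delta_{\vphi,\psi}^{it}=w_t\Delta_\psi^{it}$, so that
$$e^{itA}(x\zeta y)=\sigma_t^\vphi(x)\,(e^{itA}\zeta)\,\sigma_t^\psi(y)\;.$$
We write $\cL$ for $\rL^2(M)$ with this representation, and $\rho$ for its spectral type. Exchanging $\vphi$ and $\psi$ replaces $\rho$ by $\check\rho$. Let $\cA\subset\cT$ be the C$^*$-algebras generated by the $s(\xi)$ and by the $\ell(\xi)$, respectively.

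\begin{lem}\label{lem.dilation}
Let $q\in M^\psi$ be a projection. There are a representation $\cK\supset\cL q$ and an isometric intertwiner $H\ot\cK\to\cK$, written $\xi\ot\zeta\mapsto\ell(\xi)\zeta$, such that $s(\xi)\zeta=\ell(\xi)\zeta+\ell(S\xi)^*\zeta$ for $\zeta\in\cL q$. The spectral type of $\cK$ is dominated by that of $\cF(H)\ot\cL q$.
\end{lem}

\begin{proof}
For $T\in\cT$, let $\Theta(T)$ be the compression to $\cL q$ of an invariant mean over $t\in\R$ of $e^{-itA}\Delta_\vphi^{it}\,T\,\Delta_\vphi^{-it}e^{itA}$. The map $\Theta$ is unital and completely positive. It intertwines $\Ad\Delta_\vphi^{it}$ and $\Ad e^{itA}$, and it restricts to left multiplication on $\cA$. Let $\cK$ be its minimal Stinespring dilation. Since $\Ad\Delta_\vphi^{it}$ is point-norm continuous on $\cT$, the space $\cK$ carries a continuous covariant representation. Since $\Theta$ is multiplicative on $\cA$, the subspace $\cL q$ is $\cA$-invariant.

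On $\cL q$ we have $\ell(S\xi)^*=s(\xi)-\ell(\xi)$. So the closed span of the subspaces $\ell(\xi_1)\cdots\ell(\xi_k)\cL q$, $k\ge0$, is $\cT$-invariant and equals $\cK$. This gives the last assertion.
\end{proof}

\subsection*{Translates of measures}
We call a symmetric probability measure $\om$ \emph{stable} if $\delta_0\prec\om$ and $\om\ast\om\prec\om$. Fix such an $\om$. By the Lebesgue decomposition with a parameter, there is a Borel set $R\subset\R^2$ whose sections $R_y=\{x:(x,y)\in R\}$ satisfy
$$\om|_{R_y}\ast\delta_y\prec\om\quad\text{and}\quad\om|_{\R\setminus R_y}\ast\delta_y\perp\om\;.$$
We write $y\lhd x$ if $(x,y)\in R$. We put $G(x)=\{y:y\lhd x\}$ and $h(x)=\om(G(x))$. Sets are identified modulo $\om$-null sets. Let $\Xi(x,y)=(x+y,-y)$. Then
\begin{equation}\label{eq.R}
\text{a measure $\gamma\prec\om^2$ is concentrated on $R$ if and only if $\Xi_*\gamma\prec\om^2$.}
\end{equation}
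So $\Xi$ is a nonsingular involution of $R$, and $G(-x)=-G(x)$. If $\om'\prec\om$ is also stable, the two relations $\lhd$ agree $\om'\times\om'$-almost everywhere. Indeed, on this part of $R$, the sum $x+y$ has law dominated by $\om'$. We may therefore enlarge $\om$ whenever this is convenient.

\begin{lem}\label{lem.absorb}
The following hold for $\om^3$-almost every $(x,y,z)$.
\begin{itemize}
\item[(i)] If $y\lhd x$, then $y\lhd x+z$. Hence $G(x)\subset G(x+z)$, with equality if $h(x)=h(x+z)$.
\item[(ii)] If $y\lhd x$, then $G(x+y)=G(x)$.
\item[(iii)] $y+z\lhd x$ if and only if $y\lhd x$ and $z\lhd x$.
\item[(iv)] If $y\lhd x$, $h(y)=h(x)$ and $y$ is not an atom of $\om$, then $x\lhd y$.
\end{itemize}
\end{lem}

\begin{proof}
On the set $\{y\lhd x\}$, the law of $(x+y,y,z)$ is dominated by $\om^3$. So the law of $(x+z+y,y)$ is dominated by $\om^2$, and (i) follows from \eqref{eq.R}. Applying (i) to both $(x,y)$ and $\Xi(x,y)$ gives (ii).

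On $\{y\lhd x,\ z\lhd x\}$, we have $z\lhd x+y$, so that the law of $(x+y+z,y,z)$ is dominated by $\om^3$. By \eqref{eq.R}, $y+z\lhd x$. Conversely, on $\{y+z\lhd x\}$, the law of $(x+y+z,y,z)$ is dominated by $\om^3$ by the definition of $R$. Subtracting $z$ shows that the law of $(x+y,y)$ is dominated by $\om^2$. So $y\lhd x$, and likewise $z\lhd x$.

In the situation of (iv), $G(y)\subset G(x+y)=G(x)$, and thus $G(y)=G(x)$. Since $x$ and $y$ are independent, this common value $G_0$ is one of the countably many atoms of the law of the map $G$, which takes values in the measure algebra of $\om$. Let $E$ be the set of non-atoms $u$ of $\om$ with $G(u)=G_0$. We may assume that $\tau=\om|_{E\cap G_0}$ is nonzero, because $y\in E\cap G_0$.

By (ii), $\Xi$ maps $E\times G_0$ nonsingularly into itself. So $G_0$ is symmetric, and then so is $E$. Using (iii) as well, we get $\tau\ast\delta_u\prec\tau$ for $\tau$-almost every $u$. By symmetry, $\tau$ is carried by the Borel subgroup $\{u:\tau\ast\delta_u\sim\tau\}$ of $\R$. By Mackey's theorem \cite[Theorem 7.1]{Ma57}, a standard Borel group with a quasi-invariant measure is locally compact and the measure is equivalent to Haar measure. A second countable locally compact group with an injective continuous homomorphism to $\R$ is countable or equal to $\R$. As $\tau$ is continuous, we get $\tau\sim\lambda$. Then $E\cap G_0\subset R_u$ for every $u$. So $G_0=\R$, and $x\lhd y$.
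\end{proof}

Let $\beta\prec\om$ be symmetric. We call a set $E$ \emph{$\beta$-invariant} if $1_E(x)=1_E(x+y)$ for $\om\times\beta$-almost every $(x,y)\in R$. By Lemma \ref{lem.absorb}, this is equivalent to $\om_\beta$-invariance. The measure $\ov\mu$ is equivalent to the law of $x+y$ under $(\mu\times\om_\mu)|_R$. By parts (ii) and (iii) of the lemma, $\ov\mu\sim\om|_E$, where $E$ is the smallest $\mu$-invariant set that carries $\mu$. Since $\mu\prec\ov\mu\prec\om_\mu$, the restriction of $\ov\mu$ to $\R\setminus\{0\}$ determines the class of $\om_\mu$. Put
$$Y_\beta=\{x:\beta(G(x)\setminus\{0\})>0\}\quad\text{and}\quad Z_\beta=\R\setminus Y_\beta\;.$$
These sets are symmetric and $\om$-invariant, and they depend only on the class of $\om_\beta$. We have $\mu_\is=\mu_c|_{Z_\mu}$. If $\mu$ has a nonzero atom, then $Y_\mu=\R$ and $\delta_\Lambda\prec\ov\mu$.

If $\mu_c\ne0$, let $\om_1$ be the normalization of $\mu_c\ast\om$ and put $g(y)=\om_1(R_y)$. By Lemma \ref{lem.absorb}, $g(y+z)\le g(y)$ almost everywhere, and $g(y)$ is at least the normalized $\mu_c$-measure of $R_y$. Since $\mu_c\prec\om_1$, it follows that
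\begin{equation}\label{eq.mobile}
\mu\text{ is mobile if and only if }\|g\|_{\rL^\infty(\om_1)}=1\;.
\end{equation}
So mobility depends only on the class of $\mu_c\ast\om$. The same is true for $Y_\mu$ if $\mu$ has no nonzero atom. If $\mu$ is mobile, then $\mu_\is=0$.

Finally, let $X$ also denote multiplication by the variable on $\rL^2(\om)$. Let $T_y$ be the partial isometry of $\rL^2(\om)$ given by translation by $y$, weighted by the square root of the Radon--Nikodym derivative. Then $T_y^*T_y=1_{R_y}$, $T_y^*=T_{-y}$ and $e^{itX}T_ye^{-itX}=e^{ity}T_y$. Suppose that $K$ contains $\rL^2(\beta)$ as an orthogonal subrepresentation, and let $f\in\rL^2(\beta)$ have bounded support. Define operators on $\cF(K)\ot\rL^2(\om)$ by
\begin{equation}\label{eq.stilde}
\widetilde\ell(f)(\zeta\ot v)=\bigl(y\mapsto f(y)\,\zeta\ot T_{-y}v\bigr)\;,\qquad\widetilde s(f)=\widetilde\ell(f)+\widetilde\ell(Sf)^*\;,
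\end{equation}
where $y$ is the variable of the new first letter. We have $\|\widetilde\ell(f)\|\le\|f\|$. The slices of $\widetilde s(f)$ are the operators $s(y\mapsto f(y)\langle T_{-y}v,w\rangle)$. So $\widetilde s(f)$ belongs to $\Gamma(K)\ovt\rB(\rL^2(\om))$, and it commutes with $\Delta^{it}\ot e^{itX}$. Using right creation operators, we define $\widetilde s\,'(f)\in\Gamma(K)'\ovt\rB(\rL^2(\om))$ in the same way.

\section{Comparison of two free quasi-free states}\label{sec.compare}

In this section and the next, $M$ has two presentations $(M,\vphi)=\Gamma(H)$ and $(M,\psi)=\Gamma(K)$. Their spectral invariants are $(\mu,m)$ and $(\nu,n)$, and $V_t$ is the group acting on $K$. We fix a stable $\om$ that dominates $\mu$, $\nu$ and $\rho$.

A \emph{splitting} consists of decompositions $H=H^0\oplus H^1$ and $K=K^0\oplus K^1$ into symmetric spectral subspaces with $H_a\subset H^0$ and $K_a\subset K^0$. We put $P=\Gamma(H^0)$ and $Q=\Gamma(K^0)$. The splitting is \emph{compatible} if $P=Q$ and the $\vphi$-preserving conditional expectation $\rE_P$ also preserves $\psi$. In that case, $w_t\in P$, and $\rL^2(M)\ominus\rL^2(P)$ is the direct sum over $k\ge1$ of the spaces
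$$\cW_k=\rL^2(P)\ot K^1\ot\rL^2(P)\ot\cdots\ot K^1\ot\rL^2(P)\qquad(k\text{ copies of }K^1)\;.$$
Since $\Delta_\vphi^{it}\zeta=w_t(\Delta_\psi^{it}\zeta)w_t^*$, the group $\Delta_\vphi^{it}$ acts on $\cW_k$ as
\begin{equation}\label{eq.legs}
\Delta_{\vphi,\psi}^{it}\ot V_t\ot\Delta_\psi^{it}\ot\cdots\ot V_t\ot\Delta_{\psi,\vphi}^{it}\;.
\end{equation}
Let $y_j$ be the spectral variable of the $j$-th copy of $K^1$. Let $a_j$ and $c_j$ be the sums of the variables to its left and to its right. Then $x=a_j+y_j+c_j$ is the variable of $\Delta_\vphi$, and the type of $(a_j,y_j,c_j)$ is dominated by $\rho\times\nu_c\times\check\rho$. We identify $\xi\in H$ with $s(\xi)\xi_\vphi$.

\begin{prop}\label{prop.dominant}
Assume that the splitting is compatible, and let $\xi\in H^1$. The spectral measure of the component of $\xi$ in $\cW_k$ is concentrated on the set where $a_j\lhd y_j$ and $c_j\lhd y_j$ for some $j$.
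\end{prop}

\begin{proof}
We may assume that $\xi$ has bounded spectrum. Throughout, ``almost everywhere'' refers to the spectral measure in the statement.

\emph{Step 1: $h(x)=\max_jh(y_j)$ almost everywhere.} For $t\ge0$, let $M_t$ be generated by $P$ and $\Gamma(H^1[h\le t])$, and let $N_t$ be generated by $P$ and $\Gamma(K^1[h\le t])$. A word orthogonal to $\rL^2(N_t)$ has a letter with $h(y_j)>t$, and then $h(x)>t$ by Lemma \ref{lem.absorb}(i). So $H^1[h\le t]\subset\rL^2(N_t)$, and $M_t\subset N_t$. By symmetry, $M_t=N_t$. The projection onto $\rL^2(M_t)$ acts on $H^1$ as the indicator function of $h(x)\le t$, and on $\cW_k$ as that of $\max_jh(y_j)\le t$. Letting $t$ run over the rationals proves the claim.

\emph{Step 2: if we cut $\cW_k$ just before or just after a copy of $K^1$, and $a,b$ are the sums of the variables on the two sides, then $a\lhd b$ or $b\lhd a$ almost everywhere.} Let $\cP$ be the space of complex measures $\gamma_1+\gamma_2$ on $\R^2$ such that the law of $(a+b,a)$ under $|\gamma_1|$ and the law of $(a+b,b)$ under $|\gamma_2|$ are dominated by $\om^2$. By \eqref{eq.R}, a measure in $\cP$ that is dominated by $\om^2$ is concentrated on $\{a\lhd b\}\cup\{b\lhd a\}$.

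Let $\zeta,\zeta'\in\cF(K)$ be elementary tensors of vectors with bounded spectrum, and write $\zeta'=\xi_\psi u$ with $u\in M$. Using Wick words for $K$, and writing $V_t$ also for its action on $\cF(K)$, put
$$F_{\zeta,\zeta'}(s,t)=\langle w_s\,W(V_s\zeta)(V_t\zeta')\,w_t^*,\xi\rangle=\langle s(\xi)^*e^{isA}\zeta,e^{itA}\zeta''\rangle\;,\quad\text{where }\zeta''=\xi_\vphi u^*\;.$$
By Lemma \ref{lem.dilation} with $q=1$, this equals
$$\langle\ell(S\xi)e^{isA}\zeta,e^{itA}\zeta''\rangle+\langle e^{isA}\zeta,\ell(\xi)e^{itA}\zeta''\rangle\;.$$
Since $\ell$ is an intertwiner, the first term is $\int e^{i(s-t)a-itx'}\,d\gamma(x',a)$ for a complex measure $\gamma\prec\mu\times\rho$. This is the Fourier transform of a measure in the variables $a$ and $b=-x'-a$, under which $(a+b,a)$ has law dominated by $\om^2$. The second term is handled in the same way, with $a$ and $b$ exchanged. So $F_{\zeta,\zeta'}$ is the Fourier transform of a measure in $\cP$.

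If $\zeta=\zeta_1\ot\eta$ and $\zeta'=\eta'\ot\zeta_2$, then \eqref{eq.wick} gives $W(\zeta)\zeta'=\zeta\ot\zeta'+\langle\eta',S\eta\rangle W(\zeta_1)\zeta_2$. Hence
$$\langle w_s(V_s\zeta\ot V_t\zeta')w_t^*,\xi\rangle=F_{\zeta,\zeta'}(s,t)-\langle V_{t-s}\eta',S\eta\rangle\,F_{\zeta_1,\zeta_2}(s,t)\;.$$
The last term is absent if $\zeta$ or $\zeta'$ is the vacuum. Multiplication by $\langle V_{t-s}\eta',S\eta\rangle$ corresponds to convolution with a measure on $\{(-z,z)\}$ whose law in $z$ is dominated by $\nu$. This operation preserves $\cP$.

Now take $\zeta\ot\zeta'\in\cW_k$, factored at the given cut. The left hand side is then the Fourier transform of the joint spectral measure of $(a,b)$ between $\zeta\ot\zeta'$ and $\xi$. This measure is dominated by $\om^2$ and belongs to $\cP$. Since these tensors are total in $\cW_k$, the claim follows.

\emph{Step 3.} By Step 1, we may restrict to the set where $h(y_j)=h(x)$ for a given $j$. We drop the index $j$. By Lemma \ref{lem.absorb}(i), $h(a+y)=h(x)$ and $G(a+y)=G(y)$. By Step 2, $c\lhd a+y$ or $a+y\lhd c$. In the second case, $h(c)=h(x)=h(a+y)$ by Lemma \ref{lem.absorb}(ii). Since $a+y$ has a continuous law, Lemma \ref{lem.absorb}(iv) again gives $c\lhd a+y$. As $c$ is independent of $(a,y)$ under $\om^3$, we conclude that $c\lhd y$. In the same way, $a\lhd y$.
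\end{proof}

\begin{cor}\label{cor.isolated}
Assume that $\mu$ and $\nu$ have no nonzero atoms and that the splitting with $H^1=H_c$ and $K^1=K_c$ is compatible. Then $Z_\mu=Z_\nu=:Z$, and the $P$-subbimodules $\cE(H_c[Z])$ and $\cE(K_c[Z])$ of $\rL^2(M)$ coincide. If moreover $\vphi=\psi$ or $P$ is abelian, then $H_c[Z]\cong K_c[Z]$ as representations.
\end{cor}

\begin{proof}
By \eqref{eq.legs} and symmetry, $\mu_c\ast\om\sim\nu_c\ast\om$, so that $Z_\mu=Z_\nu$. Let $\xi\in H_c[Z]$ and let $j$ be as in Proposition \ref{prop.dominant}. By Lemma \ref{lem.absorb}, $y_j\in Z$ and $y_i\lhd y_j$ for all $i\ne j$. By the definition of $Z_\nu$, there can be no such $i$. So $\xi\in\cE(K_c[Z])$, and the bimodules coincide by symmetry.

If $\vphi=\psi$, the multiplicity functions agree on $Z$, because they give the center valued dimension of this module over $P\ovt\rL^\infty(Z,\mu_c)\ovt P^{\rm op}$. If $P=\rL^\infty(\Sigma,ds)$, write $\psi=\vphi(e^f\,\cdot\,)$ for a real function $f$ on $\Sigma$. Disintegrating the bimodule and the group $\Delta_\psi^{it}$ over $\Sigma^2$, we find that $K_c[Z]$ is isomorphic to the translate of $H_c[Z]$ by $f(s)-f(s')$, for almost every $(s,s')$. Comparing $(s,s')$ with $(s,s'')$ shows that $H_c[Z]$ is isomorphic to its own translate by $f(s')-f(s'')$, for almost every $(s',s'')$. So $H_c[Z]\cong K_c[Z]$.
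\end{proof}

When $\vphi\ne\psi$, the variables $a_j$ and $c_j$ need not have laws dominated by $\om_\nu$. The next proposition shows that their sum nevertheless preserves the $\nu$-invariant sets.

\begin{prop}\label{prop.invariant}
Assume that $\mu$ has no nonzero atom and let $E$ be $\nu$-invariant. For $\rho\times\om\times\check\rho$-almost every $(a,y,c)$ with $y\in E\cap Y_\mu$, $a\lhd y$ and $c\lhd y$, we have $a+y+c\in E$.
\end{prop}

\begin{proof}
Equip $\cM=M_2(\C)\ot M$ with the balanced state $\frac12(\vphi\oplus\psi)$. Let $\cQ$ be the algebra of elements of $\cM\ovt\rB(\rL^2(\om))$ that commute with $\Delta^{it}\ot e^{itX}$. Denote its diagonal corners by $\cQ_\vphi$ and $\cQ_\psi$, and write $Y=Y_\mu$.

\emph{The projection $1_E$ is central in $\cQ_\psi$.} Let $T\in1_{\R\setminus E}\cQ_\psi1_E$, $b\in M'$ and $v,w\in\rL^2(\om)$. We have
\begin{align*}
\langle T(\xi_\psi\ot e^{irX}v),\Delta_\psi^{it}b\xi_\psi\ot w\rangle&=\langle T(\xi_\psi\ot v),\Delta_\psi^{i(t-r)}b\xi_\psi\ot e^{-irX}w\rangle\\
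&=\langle\Delta_\psi^{it}b^*\xi_\psi\ot e^{irX}v,T^*(\xi_\psi\ot w)\rangle\;.
\end{align*}
By the last expression, this function of $(r,t)$ is the Fourier transform of a measure $\gamma\prec\om|_E\times\om_\nu$. By the preceding one, $\Xi_*\gamma\prec\om|_{\R\setminus E}\times\om_\nu$. By \eqref{eq.R} and the invariance of $E$, we get $\gamma=0$. So $T=0$.

\emph{If $z$ is central in $\cQ_\vphi$, then $z1_Y\in1\ot\rL^\infty(\om)$.} Since $z$ commutes with $\rL^\infty(\om)$, it belongs to $M^\vphi\ovt\rL^\infty(\om)$. Put $z^\circ=z-1\ot(\vphi\ot\id)(z)$. For $f\in\rL^2(\mu_c)$, apply the equality $\widetilde s(f)z=z\widetilde s(f)$ to $\xi_\vphi\ot v$. Keep only the words of length at least two whose first letter is in $H_c$. The right hand side has no such words, so $\widetilde\ell(f)z^\circ(\xi_\vphi\ot v)=0$. Thus $1_{R_y}z^\circ=0$ for $\mu_c$-almost every $y$, which means that $1_Yz^\circ=0$.

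Extend $1_E$ to a central projection $z\oplus1_E$ of $\cQ$ and write $z1_Y=1_F$. We now construct off-diagonal operators. Let $\Om$ be the cyclic vector of $\cM$. Let $\mathbf T$ be the contraction on $\rL^2(\cM)\ot\rL^2(\om)$ that acts as $T_{-a}$ in the fiber over the spectral value $a$ of $\log\Delta$. For $b\in\cM$, define
$$D_b(x'\Om\ot v)=(x'\ot1)\mathbf T(b\Om\ot v)\qquad(x'\in\cM')\;.$$
The Tomita operator maps $f(\log\Delta)b\Om$ to $\ov f(-\log\Delta)b^*\Om$. Applying this to $f(a)=\langle T_{-a}v,w\rangle$ gives $D_{b^*}\subset D_b^*$. So $D_b$ is closable. Its closure commutes with $\cM'\ot1$ and with $\Delta^{it}\ot e^{itX}$, and is therefore affiliated with $\cQ$. In particular, it commutes with $z\oplus1_E$. For $b\in e_{12}\ot M$, evaluation at $e_{22}\Om\ot v$ gives $z\mathbf T(b\Om\ot v)=\mathbf T(b\Om\ot1_Ev)$. Hence $1_FT_{-a}=1_YT_{-a}1_E$ for $\rho$-almost every $a$. In other words,
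\begin{equation}\label{eq.EF}
y\in E\iff y+c\in F\qquad\text{for $\om|_Y\times\check\rho$-almost every $(y,c)\in R$.}
\end{equation}

Let $(a,y,c)$ be as in the statement and put $x=a+y+c$. Then $x-a\in F$ by \eqref{eq.EF}. Since $a\lhd y+c$, the pair $(x,-a)$ lies in $R$ and has law dominated by $\om|_Y\times\check\rho$. So \eqref{eq.EF} applies to this pair and gives $x\in E$.
\end{proof}

\section{A criterion for the conjugacy of free Araki--Woods subalgebras}\label{sec.criterion}

In this section, we assume that $\dim H_a\le1$ and $\dim K_a\le1$. Then $M^\vphi=\Gamma(H_a)$ and $M^\psi=\Gamma(K_a)$ are abelian. For any splitting, $P$ is either $M^\vphi$ or a type III factor, and similarly for $Q$.

\begin{lem}\label{lem.conj}
Assume that a splitting satisfies the following two conditions.
\begin{itemize}
\item[(a)] $K^0$ is disjoint from $H^1\ot L$ for every representation $L$.
\item[(b)] For every nonzero projection $q\in M^\psi$, the spectral type of $\cL q$ is not dominated by that of $H^1\ot\cF(H)\ot\cL q$.
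\end{itemize}
Then there is an isometry $v\in M$ such that $vv^*\in P$, $vQv^*\subset P$ and $\psi(v^*\,\cdot\,v)$ is $\rE_P$-invariant.

If the conditions also hold with the two presentations exchanged, then $v$ is unitary and $vQv^*=P$. So the splitting becomes compatible after conjugating the second presentation by $v$.
\end{lem}

\begin{proof}
Let $\cX\ne0$ be the part of $\cL q$ that is disjoint from $H^1\ot\cF(H)\ot\cL q$. In the dilation $\cK$ of Lemma \ref{lem.dilation}, $\cX$ is orthogonal to $\ell(\xi_1)\cdots\ell(\xi_k)\cK$ as soon as one $\xi_i$ is in $H^1$. By \eqref{eq.wick}, every Wick word with a letter in $H^1$ maps $\cX$ into $\cX^\perp$. By normality,
\begin{equation}\label{eq.EP}
\langle x\zeta,\zeta'\rangle=\langle\rE_P(x)\zeta,\zeta'\rangle\quad\text{for all }x\in M
\end{equation}
and all $\zeta,\zeta'\in\ov{P\cX}$. The left module $\ov{M\cX}$ is $e^{itA}$-invariant, so it equals $\cL q'$ for a nonzero projection $q'\in M^\psi q$. By a maximality argument, we find a closed $e^{itA}$-invariant left $P$-submodule $\cY\subset\cL$ such that $\ov{M\cY}=\cL$ and \eqref{eq.EP} holds on $\cY$.

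Write $\cY\cong\bigoplus_i\rL^2(P)p_i$ for projections $p_i\in P$. By \eqref{eq.EP}, this extends to a left $M$-modular unitary $\bigoplus_i\rL^2(M)p_i\to\rL^2(M)$. This unitary has the form $(\zeta_i)\mapsto\sum_i\zeta_iv_i$, where $v_i\in M$, $v_iv_j^*=\delta_{ij}p_i$ and $\sum_iv_i^*v_i=1$.

If $P$ is a type III factor, we can take a single $p_i=1$, and $v=v_i$ is unitary. Suppose that $P$ is abelian. The algebra
$$\{x\in M:\cY x\subset\cY\}=\{x\in M:v_ixv_j^*\in P\text{ for all }i,j\}$$
is of type I and $\sigma^\psi$-invariant. By (F3), it is abelian. So the $p_i$ are mutually orthogonal, and we put $v=\sum_iv_i$.

In both cases, $v$ is an isometry, $p=vv^*\in P$ and $\cY=\rL^2(P)v$. The invariance of $\cY$ means that $\sigma_t^\vphi(v)w_tv^*\in P$ for all $t$. The adjoint of this element is the cocycle derivative of $\psi'=\psi(v^*\,\cdot\,v)$ with respect to $\vphi$. By Connes' converse of the cocycle theorem \cite[Theorem VIII.3.21]{Ta03}, applied in $P$, we get $\psi'=\psi'\circ\rE_P$. As in \eqref{eq.legs}, the modular group of $\psi'$ on $\rL^2(pMp)\ominus\rL^2(pPp)$ has the form $H^1\ot L$. By (a), $vs(\eta)v^*\in P$ for all $\eta\in K^0$. So $vQv^*\subset P$.

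Assume that we also have an isometry $v'$ with $v'Pv'^*\subset Q$, and put $u=vv'$. Then $uPu^*\subset P$. We claim that $u\in P$ or $P=\C$. Indeed, $u^\circ=u-\rE_P(u)$ satisfies $u^\circ x=(uxu^*)u^\circ$ for all $x\in P$. Left multiplication by $u^\circ$ thus intertwines the trivial $P$-bimodule with $\rL^2(M)\ominus\rL^2(P)$, where the left action is twisted by $\Ad u$. The latter embeds in a multiple of the coarse bimodule. If $P$ is diffuse, this forces $u^\circ=0$.

If $P=\C$, then $v$ is unitary and $Q=\C$. If $P$ is diffuse abelian, the isometry $u\in P$ is unitary. If $P$ is of type III, then so is $Q$, and $v$, $v'$ and $u$ are unitary. In the last two cases, $v$ is unitary and $P=uPu^*\subset vQv^*\subset P$.
\end{proof}

A \emph{limit} $\chi$ is a sequence $t_k\to+\infty$ together with a free ultrafilter. For a representation $L$, let $\chi(L)$ be the weak limit of the corresponding unitaries along the ultrafilter. It is a function of the generator of $L$, and $\chi(L\ot L')=\chi(L)\ot\chi(L')$.

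\begin{lem}\label{lem.AO}
If $\chi(K_c)\ne0$, then $\chi(\cL q)\ne0$ for every nonzero projection $q\in M^\psi$.
\end{lem}

\begin{proof}
Put $v_k=e^{it_kA}$ and suppose that $v_k\to0$ weakly on $\cL q$. In the Hilbert space ultrapower of $\cL$, consider the closed span of the vectors $(Tv_k\zeta)_k$ with $T\in J\cT J$ and $\zeta\in\cL q$. For $\xi,\xi'\in H$, the commutators $[s(U_{t_k}\xi),J\ell(\xi')J]$ are bounded multiples of the projection onto $\C\xi_\vphi$. It follows that $(\sigma_{t_k}^\vphi(x)Tv_k\zeta)_k=(Tv_kx\zeta)_k$ for $x\in\cA$. So our subspace carries commuting representations of $\cA$ and $J\cT J$. Since $\cT$ is nuclear, the functional
$$\Psi(x\ot y')=\lim_k\langle v_k^*y'v_k\,x\,q\xi_\psi,q\xi_\psi\rangle$$
is continuous on $\cA\ot_{\min}J\cA J$.

On $M'$, we have $\Ad v_k^*=\Ad\Delta_\psi^{-it_k}$. The limit of these maps is completely positive and state preserving, hence normal. So $\Psi$ is defined and separately normal on $M\odot M'$. The C$^*$-algebra $\cA\subset\cT$ is exact. By Kirchberg's theorem \cite[Theorem 9.3.1]{BO08}, the natural map $\cA^{**}\odot B^{**}\to(\cA\ot_{\min}B)^{**}$ is therefore continuous for the minimal norm, for every C$^*$-algebra $B$. Thus $\Psi$ is continuous on $M\ot_{\min}M'$.

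We now use the second presentation. For $\eta,\eta'\in K_c$, since $q\in\Gamma(K_a)$, we have
$$\Psi(s(\eta)\ot s'(\eta')^*)=\psi(q)^2\langle\chi(K_c)\eta,\eta'\rangle\;.$$
There is a nonzero spectral subspace of $K_c$ with bounded spectrum on which $|\chi(K_c)|\ge c>0$. It is infinite dimensional. So it contains orthonormal sequences $(\eta_i)$ and $(\eta_i')$ with $\langle\chi(K_c)\eta_i,\eta_i'\rangle\ge c$. Then $\Psi$ is at least $\psi(q)^2cN$ on $\sum_{i\le N}s(\eta_i)\ot s'(\eta_i')^*$. Writing $s(\eta_i)=\ell(\eta_i)+\ell(S\eta_i)^*$ shows that this sum has minimal norm $O(\sqrt N)$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop.nonmixing}
Assume that $H_c$ is not mixing. Then $K_c$ is not mixing, and the following hold.
\begin{itemize}
\item[(i)] $\mu_c$ is dominated by the law of $a+y+c$ under the restriction of $\rho\times\nu_c\times\check\rho$ to the set $\{a\lhd y,\ c\lhd y\}$.
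\item[(ii)] For $\mu_c$-almost every $x$, we have $p\,\cL[G(x)]\ne0$ for all nonzero projections $p\in M^\vphi$.
\end{itemize}
\end{prop}

\begin{proof}
Call a limit $\chi$ \emph{good} if $\chi(H_c)\ne0$. Good limits exist by assumption. For a good $\chi$ and $0<c<1$, consider the splitting in which $H^1$ and $K^1$ are the spectral subspaces where $|\chi|\le c$. Condition (a) of Lemma \ref{lem.conj} holds in both directions. Since
$$\|\chi(H^1\ot\cF(H)\ot\cL q)\|\le c\,\|\chi(\cL q)\|\;,$$
Lemma \ref{lem.AO} shows that condition (b) holds as soon as $\chi(K_c)\ne0$. By the same reasoning, the exchanged condition (b) holds because $\chi(H_c)\ne0$. So $P$ embeds in $Q$. For small $c$, the algebra $P$ is nonabelian, and hence $\chi(K_c)\ne0$. Thus $K_c$ is not mixing. By Lemma \ref{lem.conj}, each of these splittings becomes compatible after a unitary conjugacy of the second presentation. Such a conjugacy does not change $\cL$, up to isomorphism, as a left $M$-module with a flow.

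The subspaces $H^1$ obtained in this way span $H_c$. Indeed, suppose that their common orthogonal complement $H_*\subset H_c$ is nonzero. On $H_*$, the good limits are unitary and all other limits vanish. So the weak closure of $\{U_t|_{H_*}\}$ is contained in $\mathcal G\cup\{0\}$, where $\mathcal G$ is the closure in the unitary group. Hence $\mathcal G$ is locally compact. By Weil's lemma \cite[Theorem 9.1]{HR63}, either $\mathcal G$ is compact or $\R\to\mathcal G$ is a homeomorphism. The first case contradicts weak mixing, and the second contradicts the existence of a good limit.

Countably many of the $H^1$ already span $H_c$, so (i) follows from Proposition \ref{prop.dominant}. For (ii), write $M^\vphi=\rL^\infty(\Sigma,ds)$. Let $\int\delta_s\times\rho_s\,ds$ be the joint spectral type of $M^\vphi$ and $A$ on $\cL$. For $\xi\in H^1$ with spectral measure $\mu_\xi$, the joint law of $(s,x)$ is $ds\times\mu_\xi$, by freeness. In $\cW_k$, the algebra $M^\vphi$ acts on the first leg. On the set where $a_j\lhd y_j$, we have $a_j\lhd y_j+c_j$. On this set, the law of $(s,x,a_j)$ is therefore dominated by $ds\,d\om(x)\,d\rho_s(a_j)$ and concentrated on $\{-a_j\lhd x\}$. By Proposition \ref{prop.dominant}, these sets cover the whole spectral measure. So $\rho_s(G(-x))>0$ for $ds\times\mu_\xi$-almost every $(s,x)$. Since $\mu_c$ is symmetric, (ii) follows.
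\end{proof}

\begin{prop}\label{prop.immobile}
Assume that $H_c$ is not mixing and that $\mu$ is not mobile. Then the splitting with $H^1=H_c$ and $K^1=K_c$ is compatible after a unitary conjugacy of the second presentation.
\end{prop}

\begin{proof}
Proposition \ref{prop.nonmixing} applies in both directions. By its first part, $\om_1\sim\mu_c\ast\om\sim\nu_c\ast\om$. So $\nu$ is not mobile either, and the situation is symmetric. Condition (a) of Lemma \ref{lem.conj} is clear. By \eqref{eq.mobile}, the function $g$ has essential supremum less than $1$ on the spectral type of $H_c\ot\cF(H)\ot\cL q$. To get (b), it suffices to show that $\|g(A|_{\cL q})\|=1$ for every nonzero projection $q\in M^\psi$.

Apply Proposition \ref{prop.nonmixing}(ii) with the presentations exchanged, and use Lemma \ref{lem.absorb}(i). For $\om_1$-almost every $x$, no nonzero projection of $M^\psi$ annihilates $\cL[G(x)]$ on the right. The closure of $M\cL[G(x)]$ is a flow invariant left module, so it equals $\cL$. Hence $\cA\,\cL[G(x)]q$ is total in $\cL q$.

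Let $\cK$ be the dilation of $\cL q$ and put $\cK_0=\cK\ominus\ell(H)\cK$. For every $N$, we have
$$\cK\cong\bigoplus_{k<N}(H^{\ot k}\ot\cK_0)\ \oplus\ (H^{\ot N}\ot\cK)\;.$$
Let $A_N$ be the generator of the flow on the last legs only, and put $e_N(x)=1_{G(x)}(A_N)$. By Lemma \ref{lem.absorb}(iii), for almost every $x$, the subspace $\cK[G(x)]$ is invariant under all $\ell(\xi)^*$, and $e_N(x)$ fixes $\ell(\xi_1)\cdots\ell(\xi_k)\cK[G(x)]$ whenever $N\ge k$. So $e_N(x)\zeta\to\zeta$ for all $\zeta\in\cL q$ and $\om_1$-almost every $x$. Integrating over $x$, we get $g(A_N)\zeta\to\zeta$.

The spectral type of $A_N$ is dominated by that of $\cF(H)\ot\cL q$. Since $g(y+z)\le g(y)$, we get $\|g(A_N)\|\le\|g(A|_{\cL q})\|$. So the latter norm equals $1$.
\end{proof}

\section{Isomorphisms of free Araki--Woods factors}

\begin{lem}\label{lem.equiv}
Let $B=\Gamma(K)$, where $K\ne0$ has continuous spectral type $\beta\prec\om$. Let $L$ and $L'$ be representations with spectral types $\om|_E$ and $\om|_{E'}$. Then $\cE(L)\cong\cE(L')$ as bimodules with a flow in each of the following cases.
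\begin{itemize}
\item[(i)] Both have infinite multiplicity, and $E'$ is the smallest $\beta$-invariant set containing $E$.
\item[(ii)] $E=E'\subset Y_\beta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cR$ be the algebra of flow invariant elements of $B'\ovt\rB(\rL^2(\om))\ovt B$. The two bimodules correspond to projections in $\cR\ovt\rB(\ell^2)$, and we must show that these are equivalent. Since the modular group of $B$ is weakly mixing, $\rL^\infty(\om)$ is maximal abelian in $\cR$. Slicing the outer legs with the vacuum state gives a faithful normal conditional expectation $\rE:\cR\to\rL^\infty(\om)$. The operators $\widetilde s(f)$ on the last two legs and $\widetilde s\,'(f)$ on the first two legs belong to $\cR$.

A central projection of $\cR$ has the form $1_F$. It commutes with all $\widetilde s(f)$, so $F$ is $\beta$-invariant. In case (i), the two projections are therefore properly infinite with the same central support, and we are done.

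For (ii), it suffices to show that every central projection $1_D$ for which $\cR1_D$ is semifinite satisfies $D\cap Y_\beta=\emptyset$. The two projections then lie in the type III part and have the same central support. On $\cR1_D$, the modular group of $\om\circ\rE$ is implemented by unitaries that commute with $\rL^\infty(D)$, and hence belong to $\rL^\infty(D)$. So there is a $\sigma$-finite measure $\tau\sim\om|_D$ such that $\tau\circ\rE$ is a trace on $\cR1_D$.

Take $F\subset D$ with $\tau(F)<\infty$, and put $T=\widetilde s(f)1_F$ and $T'=\widetilde s\,'(f)1_F$. By \eqref{eq.stilde}, $\rE(T^*T)=\rE(T'^*T')\le\|f\|^21_F$, while
$$\rE(TT^*)=\int e^{y}|f(y)|^2\,T_{-y}1_FT_y\,d\beta(y)\;,\qquad\rE(T'T'^*)=\int e^{-y}|f(y)|^2\,T_{-y}1_FT_y\,d\beta(y)\;.$$
These two elements have the same finite integral for $\tau$. Taking $f$ supported in either half line, we get $T_{-y}1_F=0$ for $\beta$-almost every $y$. So $F\cap Y_\beta=\emptyset$.
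\end{proof}

\begin{thm}\label{thm.normal}
There is a state preserving isomorphism $\Gamma(\mu,m)\dpr\cong\Gamma(\ov\mu,\ov m)\dpr$, where $\ov m=m$ on $Z_\mu$ and $\ov m=\infty$ on $Y_\mu$.
\end{thm}

\begin{proof}
Take $\om=\om_\mu$. We use Lemma \ref{lem.bimod}(i) together with Lemma \ref{lem.equiv}.

Suppose first that $\mu$ has a nonzero atom. By (F1), we may assume that $\mu\sim\mu\ast\delta_\Lambda$ and $m=\infty$. We may also assume that $\mu_c\ne0$. Then $H\cong H_c\oplus L\oplus\ov L$, where $L=\rL^2(\mu)\ot\ell^2$. The smallest $\mu_c$-invariant set carrying $\mu$ is invariant under translation by $\Lambda$, so it carries exactly $\ov\mu$. Lemma \ref{lem.equiv}(i) with $B=\Gamma(H_c)$ gives the result.

If $\mu$ has no nonzero atom, we split off $\Gamma(H_a)$ and assume that $\mu$ is continuous. Put $Y=Y_\mu$. We claim that there is a symmetric Borel set $C$ such that $\mu(G(x)\cap C)>0$ and $\mu(G(x)\setminus C)>0$ for almost every $x\in Y$. In the $\mu$-measure algebra of symmetric sets, let $O_\eps$ consist of the $C$ for which this fails on a set of $x$ of $\om$-measure less than $\eps$. By Fatou's lemma, $O_\eps$ is open. It is also dense. Indeed, given $0<\delta<1$, take symmetric sets $D_k$ with $1_{D_k}\to\delta$ weak$^*$. Then $C\triangle D_k\in O_\eps$ for large $k$, for any $C$. The claim follows from the Baire category theorem.

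Apply Lemma \ref{lem.equiv}(ii) with $B=\Gamma(H[C])$ and $L=H[(0,\infty)\cap Y\setminus C]$. This makes the multiplicity infinite on $Y\setminus C$. Exchanging $C$ and its complement, we make it infinite on $Y\cap C$ as well. Now $H\cong H\oplus L\oplus\ov L$, where $L=\rL^2(\mu|_Y)\ot\ell^2$. Lemma \ref{lem.equiv}(i) with $B=\Gamma(H)$ replaces $\mu|_Y$ by $\ov\mu|_Y$. Finally, $\ov\mu\sim\mu$ on $Z_\mu$, by the definition of $Z_\mu$.
\end{proof}

\begin{thm}\label{thm.absorb}
If $\mu$ is continuous and mobile, then $\Gamma(\mu,m)\dpr\cong\Gamma(\mu,m)\dpr\ast\Gamma(\delta_0,1)\dpr$.
\end{thm}

\begin{proof}
Take $\om=\om_\mu$. Since $\mu_\is=0$, Theorem \ref{thm.normal} and \eqref{eq.mobile} allow us to assume that $\mu\sim\ov\mu$ and $m=\infty$. We view $\rL^2(\mu)$ as a subspace of $\rL^2(\om)$. It is invariant under $T_y$ for $\mu$-almost every $y$. Put $M=\Gamma(H)$, $A_0=\Gamma(\delta_0,1)\dpr$ and $(N,\vphi)=M\ast A_0$. Write $H=H_{\le r}\oplus H_{>r}$, where the $H_{\le r}=L_r\oplus\ov{L_r}$ increase to $H$, $L_r=\rL^2(\mu)^{\oplus r}$, and $H_{>r}\cong H$.

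\emph{Step 1: almost invariant elements.} By mobility and symmetry, given finitely many $v_i\in\rL^2(\mu)$ and $\eps>0$, the set of $y<0$ with $\|T_yT_{-y}v_i-v_i\|<\eps$ for all $i$ has positive measure. Partition this set according to the approximate values of $y$ and of the vectors $T_{-y}v_i$. In this way, we find sets $D_k\subset(-\infty,0)$ of positive measure and diameter at most $1/k$ such that
\begin{equation}\label{eq.almost}
\sup_{y,y'\in D_k}\|T_{y'}T_{-y}v-v\|\to0\quad\text{for all }v\in\rL^2(\mu)\;.
\end{equation}
Fix $r$, and fix a copy of $\rL^2(\mu)$ in $H_{>r}$. Let $f_k$ be the normalized indicator function of $D_k$ in this copy. Put $\kappa_k=\|Sf_k\|\in(0,1]$ and $f_k'=\kappa_k^{-1}Sf_k$, so that $f_k'\perp f_k$. Define
$$a_k=\kappa_k^{-1}\bigl(s(f_k)^*s(f_k)-1\bigr)=\ell(f_k')\ell(f_k)+\ell(f_k)^*\ell(f_k')^*+\kappa_k\,\ell(f_k')\ell(f_k')^*\;.$$
This is a selfadjoint element of $\Gamma(H_{>r})$ with $\|a_k\|\le3$. Its law is that of $u+u^*+\kappa_kuu^*$ at the first basis vector, where $u$ is the unilateral shift. This is a centered free Poisson or semicircular law, and it has no atoms when the parameter lies in $[0,1]$. Passing to a subsequence, we assume that $\kappa_k$ converges. Let $a$ be a selfadjoint generator of $A_0$ with the limit law. The choices of $D_k$ and $a$ do not depend on $r$.

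Put $B=A_0\ast\Gamma(H_{>r})$, and define
$$\widetilde a_k=\kappa_k^{-1}\bigl(\widetilde s(f_k)^*\widetilde s(f_k)-\widetilde\ell(f_k)^*\widetilde\ell(f_k)\bigr)\;.$$
Since $\widetilde\ell(f_k)^*\widetilde\ell(f_k)\in1\ot\rL^\infty(\om)$, we may view $\widetilde a_k$ as a flow invariant selfadjoint element of $B\ovt\rB(L_r)$. Its norm is at most $3$. We have $\widetilde a_k(\Om\ot v)=\widetilde\ell(f_k')\widetilde\ell(f_k)(\Om\ot v)$. By \eqref{eq.almost}, and because $a_k\Om$ has spectrum in $[-1/k,1/k]$, we get
\begin{equation}\label{eq.lift}
(\widetilde a_k-a_k\ot1)(\Om\ot v)\to0\quad\text{for all }v\in L_r\;,\qquad\text{and}\qquad a_k\Om-\Om a_k\to0\;.
\end{equation}
The bounded sequences of pairs that satisfy \eqref{eq.lift} are closed under linear combinations, products and uniform limits. For products, use that right multiplication by $B$ commutes with $B\ovt\rB(L_r)$. The constant pair $(a,a\ot1)$ also satisfies \eqref{eq.lift}.

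\emph{Step 2: automorphisms.} The pairs $(a,a_k)$ converge in distribution to a free pair with identical diffuse laws. Such a pair generates a ${\rm II_1}$ factor, in which its two elements are approximately unitarily conjugate. Given $\eps>0$, Kaplansky's theorem thus provides a selfadjoint noncommutative polynomial $p$ such that the unitaries $u_k=\exp(ip(a,a_k))$ satisfy
$$\limsup_k\|(u_ka_ku_k^*-a)\Om\|<\eps\;.$$
Put $\widetilde u_k=\exp(ip(a\ot1,\widetilde a_k))$. This is a flow invariant unitary, and $(u_k,\widetilde u_k)$ satisfies \eqref{eq.lift}. In particular, $\|\vphi\circ\Ad u_k-\vphi\|\to0$.

Let $\widetilde u_k$ act on the last two legs of $\cE(L_r)$. Let $(J\ot J)\widetilde u_k(J\ot J)\in B'\ovt\rB(L_r)$ act on the first two legs, where $(Jv)(x)=\ov{v(-x)}$ on $L_r$. The product $V_k$ of these two unitaries is bimodular and flow invariant, and
$$\|V_k(\Om\ot v\ot\Om)-Ju_k\Om\ot v\ot u_k\Om\|\to0\quad\text{for all }v\in L_r\;.$$
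Applying $\cJ$, we get the same convergence for $\cJ V_k\cJ$ and $v\in\ov{L_r}$. By Lemma \ref{lem.bimod}(i), we obtain $\vphi$-preserving automorphisms $\alpha_k$ of $N=B\ast\Gamma(H_{\le r})$ that fix $B$. Since $\|Ju_k\Om-u_k^*\Om\|\to0$, they satisfy $\|(\alpha_k(s(\xi))-u_k^*s(\xi)u_k)\Om\|\to0$ for all $\xi\in H_{\le r}$ with bounded spectrum. So $\Ad u_k\circ\alpha_k$ asymptotically preserves $\vphi$, converges $*$-strongly to the identity on these $s(\xi)$, and maps $a_k$ to $u_ka_ku_k^*$.

Let $M_0\subset M$ be a countable, $*$-strongly dense, unital $*$-algebra over $\mathbf Q[i]$ generated by elements $s(\xi)$ with $\xi\in\bigcup_rH_{\le r}$. Letting $r\to\infty$ and $\eps\to0$, a diagonal argument gives automorphisms $\pi_j$ of $N$ and a bounded sequence $b_j\in M$ such that
\begin{equation}\label{eq.AAP}
\|\vphi\circ\pi_j-\vphi\|\to0\;,\qquad\pi_j(b_j)\to a\;,\qquad\pi_j(x)\to x\quad\text{for all }x\in M_0\;,
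\end{equation}
where the last two limits are $*$-strong.

\emph{Step 3: passing to the limit.} Write $\|x\|^\sharp=\|x\Om\|+\|x^*\Om\|$, and fix a $\|\cdot\|^\sharp$-dense sequence $(z_k)$ in $N$ in which every term occurs infinitely often. Polynomials in $M_0$ and $a$ are $*$-strongly dense in $N$. So by \eqref{eq.AAP}, for every automorphism $\gamma$ and every $z\in N$, the $\|\cdot\|^\sharp$-distance from $z$ to $\gamma\pi_j(M_0)$ tends to zero as $j\to\infty$.

Start with $\gamma_0=\id$. We inductively choose $\gamma_{k+1}=\gamma_k\pi_{j_k}$, elements $x_k\in M_0$, and finite sets $F_k$ increasing to $M_0$ with $x_k\in F_{k+1}$, such that
$$\|\vphi\circ\pi_{j_k}-\vphi\|<2^{-k}\;,\quad\|\gamma_{k+1}(x_k)-z_k\|^\sharp<2^{-k}\;,\quad\|\gamma_{k+1}(x)-\gamma_k(x)\|^\sharp<2^{-k}\ \text{ for }x\in F_k\;.$$
Then $\vphi\circ\gamma_k^{-1}$ converges in norm to a normal state $\psi$ on $N$. Also, $\gamma_k|_{M_0}$ converges pointwise $*$-strongly to a $*$-homomorphism $\gamma:M_0\to N$. We have $\psi\circ\gamma=\vphi|_{M_0}$, and $\gamma(M_0)$ is $\|\cdot\|^\sharp$-dense in $N$.

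The subalgebra $\gamma(M_0)\dpr\subset N$ therefore has $\Om$ as a cyclic vector and has the same Tomita operator as $N$. So it equals $N$. Since $N$ is a factor, the GNS representation of $\psi$ is faithful. Its composition with $\gamma$ is the GNS representation of $\vphi|_{M_0}$, which generates $M$. Thus $N\cong M$.
\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmE} and Corollaries \ref{corB}, \ref{corC}, \ref{corD}}

\begin{proof}[Proof of Theorem \ref{thmE}]
The conditions are sufficient by Theorem \ref{thm.normal} and (F4).

Conversely, identify the two factors so that $\vphi=\psi$. Then $\rho\sim\om_\mu\sim\om_\nu$, and we take $\om=\om_\mu$. The eigenvectors of $\Delta_\vphi$ span both $\cF(H_a)$ and $\cF(K_a)$. So the splitting with $H^1=H_c$ and $K^1=K_c$ is compatible. By Proposition \ref{prop.dominant} and Lemma \ref{lem.absorb}(iii), we get $\mu_c\prec\ov\nu$. Every nonzero atom of $\mu$ is an atom of $\om_\nu$, and hence of $\ov\nu$. So $\ov\mu\prec\ov\nu$ on $\R\setminus\{0\}$, and equivalence follows by symmetry. If there is no nonzero atom, then $\rL(\F_{m(0)})\cong\rL(\F_{n(0)})$, and Corollary \ref{cor.isolated} shows that $m=n$ holds $\mu_\is$-almost everywhere.
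\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
\emph{Sufficiency.} Cases (i) and (iii) follow from Theorem \ref{thm.normal}. Case (iv) follows from Theorems \ref{thm.normal} and \ref{thm.absorb}. In case (ii), we may assume that $\mu$ has no nonzero atom, that $\mu_c\ne0$ and that $c\ge1$. By Theorem \ref{thm.normal}, we may also assume that $\mu_c\sim\nu_c$ and $n=cm$ holds $\mu_c$-almost everywhere. Take a projection $p\in\rL(\F_{m(0)})$ of trace $c^{-1/2}$. By Lemma \ref{lem.bimod}(ii) and (F4), $p\Gamma(\mu,m)\dpr p\cong\Gamma(\nu,n)\dpr$. Since the factors are of type III, they are isomorphic.

\emph{Necessity when $d(\mu,m)\ge2$.} Put $(M,\vphi)=\Gamma(H)$ and $(N,\psi)=\Gamma(K)$. If $\mu$ has a nonzero atom, apply (F2) and Theorem \ref{thmE}. Otherwise, (F2) shows that $\nu$ has no nonzero atom, that $n(0)\ge2$, and that there is a state preserving isomorphism $\pi:pMp\to qNq$ for nonzero projections $p\in M^\vphi$ and $q\in N^\psi$.

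Put $M_\infty=M^\vphi\ast\Gamma(H_c^{\oplus\infty})$, and define $N_\infty$ in the same way. Then $pM_\infty p$ is the free product of infinitely many copies of $pMp$, amalgamated over the centralizer $pM^\vphi p$. So $\pi$ extends to a state preserving isomorphism $pM_\infty p\to qN_\infty q$. By Lemma \ref{lem.bimod}(ii) and (F4), these corners are $\Gamma(\mu,\infty)\dpr$ and $\Gamma(\nu,\infty)\dpr$ with their free quasi-free states. Theorem \ref{thmE} gives $\ov\mu\sim\ov\nu$ on $\R\setminus\{0\}$.

By Corollary \ref{cor.isolated}, $\pi$ maps $p\cE(H_c[Z]^{\oplus\infty})p$ onto $q\cE(K_c[Z]^{\oplus\infty})q$, where $Z=Z_\mu$. Intersecting with $\rL^2(pMp)$, we see that it maps $p\cE(H_c[Z])p$ onto $q\cE(K_c[Z])q$. Comparing center valued dimensions gives $\vphi(p)^{-2}m=\psi(q)^{-2}n$ almost everywhere for $\mu_\is$. So (ii) holds.

\emph{Necessity when $d(\mu,m)\le1$.} By (F2), $d(\nu,n)\le1$. By assumption, $H_c$ is not mixing. We identify the two factors and apply Proposition \ref{prop.nonmixing} in both directions. It gives $\mu_c\ast\om\sim\nu_c\ast\om$. Hence $Y_\mu=Y_\nu=:Y$, and $\mu$ is mobile if and only if $\nu$ is. Combining Proposition \ref{prop.nonmixing}(i) with Proposition \ref{prop.invariant}, applied to the set $E$ with $\om|_E\sim\ov\nu$, we get $\mu_c|_Y\prec\ov\nu$. In the same way, $\nu_c|_Y\prec\ov\mu$.

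If $\mu$ is mobile, then $\mu_\is=\nu_\is=0$. If it is not, Proposition \ref{prop.immobile} gives $M^\vphi\cong M^\psi$, so that $m(0)=n(0)$. Corollary \ref{cor.isolated} then shows that $\mu_\is\sim\nu_\is$, with equal multiplicities. In both cases, $\mu_c\prec\ov\nu$ and $\nu_c\prec\ov\mu$. Therefore $\om_\mu\sim\om_\nu$ and $\ov\mu\sim\ov\nu$ on $\R\setminus\{0\}$. So (iii) or (iv) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
If $\mu$ has a nonzero atom, then $0$ is an atom of $\ov\mu$. So the first statement is case (i) of Theorem \ref{thmA}.

Let $\beta\ne0$ be symmetric and absolutely continuous. The density of $\beta\ast\beta$ is positive almost everywhere near $0$, so $\om_\beta\sim\delta_0+\lambda$. Hence $\ov\beta\sim\lambda$, and $\beta$ is mobile. Now take $\mu=\delta_1+\delta_{-1}+\lambda|_{[-1/4,1/4]}$ and $\nu\sim\delta_1+\delta_{-1}+\lambda$. Both saturations are equivalent to $\lambda+\delta_\Z$, so the factors are isomorphic. But $\mu_c\ast\delta_\Z\not\sim\nu_c\ast\delta_\Z$.
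\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Since $|\chi|<1$, the measure $\mu$ is continuous. Since $\chi\ne0$, its Fourier transform does not vanish at infinity. The functions $e^{it_kx}$ also converge weak$^*$ in $\rL^\infty(\om_\mu)$. The limit $\chi$ satisfies $\chi(x+y)=\chi(x)\chi(y)$ almost everywhere, and $0<|\chi|<1$ outside $\{0\}$. Applying the inequality $|\chi(x+y)|\le|\chi(x)|$ to both $(x,y)\in R$ and $\Xi(x,y)$ shows that $y\lhd x$ only when $y=0$.

So $\ov\mu\sim\mu=\mu_\is$, and $\mu$ is not mobile. If the factors are isomorphic, case (iii) of Theorem \ref{thmA} must hold. Then $\nu$ is continuous and $\om_\nu\sim\om_\mu$. Hence $\nu\sim\ov\nu\sim\mu$, and $m=n$ almost everywhere.

The Cantor measure is the law of $\sum_{j\ge1}\pm3^{-j}$ with independent uniform signs. For $t_k=2\pi3^k$, the function $e^{it_kx}$ depends only on the signs with $j>k$. These functions converge weak$^*$ to the constant $\prod_{j\ge1}\cos(2\pi3^{-j})$, whose modulus lies in $(0,1)$.
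\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
As in the proof of Corollary \ref{corB}, $\mu$ is mobile and $\ov\mu\sim\lambda$ on $\R\setminus\{0\}$. So condition (iv) of Theorem \ref{thmA} holds, and this condition is always sufficient.
\end{proof}

\section{Further remarks}\label{sec.further}

It remains open whether the conditions of Theorem \ref{thmA} are necessary when $d(\mu,m)\le1$ and $H_c$ is mixing. By Corollary \ref{corD}, the absolutely continuous measures in this range give a single factor. So the problem only concerns pairs in which at least one measure has a singular continuous part. Hayes \cite{Ha15} distinguishes the singular measures from the Lebesgue measure, and \cite[Section 6]{HJKN24} contains further non-embedding results.

Our proof uses the absence of mixing only to obtain the conclusions of Proposition \ref{prop.nonmixing}. If statements (i) and (ii) of that proposition hold for mixing representations as well, then Theorem \ref{thmA} holds for all free Araki--Woods factors. We have not been able to decide this.

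\end{document}
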